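\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=2.5cm]{geometry}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\half}{\mathbb{H}}
\newcommand{\disc}{\mathbb{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\de}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\zu}{z_{\mathrm u}}
\newcommand{\zm}{z_{\mathrm m}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Conformal boundary conditions in the FK Ising model]{Conformal boundary conditions in the FK Ising model. The Jacobsen--Saleur family and SLE$(16/3,\rho)$}
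\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the critical FK Ising model in which the clusters touching a given boundary arc have weight $q_b$ instead of $2$. Jacobsen and Saleur predicted that such weights produce a continuous family of conformally invariant boundary conditions. We prove their prediction for the interface, in the whole range $1\le q_b\le2$ between the wired and free conditions and in arbitrary bounded simply connected domains. The interface converges to SLE$(16/3,\rho)$, where $\rho=(2-8\alpha)/3$ and $q_b=1+\cot\pi\alpha$. We also obtain a crossing formula of Cardy--Carleson type, in a triangle whose shape depends on $q_b$. The main tools are monotone approximation of the boundary weight and pairs of martingales of the exploration process.
\end{abstract}
\maketitle

\section{Introduction}

At its critical point, a planar lattice model is expected to have a conformally invariant scaling limit, and its boundary conditions are expected to become conformally invariant as well. For the spins of the Ising model, Cardy \cite{Car} found just three such conditions: plus, minus and free. The random cluster representation has non-local weights and leaves room for more.

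Jacobsen and Saleur \cite{JS} proposed to give the loops that touch the boundary a weight different from that of the other loops. They predicted that each value of this weight leads to a different conformal boundary condition, and they gave a formula for the continuously varying exponents. See also \cite{Kos,DJS}.

The mathematical results concern the two classical cases, wired and free. Smirnov's holomorphic observable \cite{Smi} led to the convergence of the FK Ising interface to SLE$(16/3)$ \cite{CDHKS}. Kemppainen and Smirnov \cite{KS15,KS16} showed that the branches of the exploration tree converge to SLE$(16/3,-2/3)$ and that the loops converge to CLE$(16/3)$. Recent preprints \cite{ADHLM,OAI} treat other bulk cluster weights.

In the continuum, the candidate limits for the intermediate weights are the boundary conformal loop ensembles of Miller, Sheffield and Werner \cite{MSW17}. Their parameter was related to a cluster weight in \cite{MSW21} by means of Liouville quantum gravity. The closest lattice result is the convergence of the fuzzy Potts model, by K\"ohler-Schindler and Lehmkuehler \cite{KL}. In that model the intermediate weights arise along random interfaces, which gives no statement about a prescribed domain.

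In this article we find the scaling limit for all boundary weights between wired and free. To our knowledge it was not known for any intermediate weight, even for a straight boundary.

\subsection{The main theorem}

Consider a discrete domain with boundary points $a,b,c$ in counterclockwise order. The arc $(ca)$ is wired, the arc $(ab)$ is free, and the clusters that touch $(bc)$ have weight $q_b$ instead of $q=2$. The \emph{interface} runs from $a$ to $c$ along the outer boundary of the cluster of $(ca)$. Precise definitions are in Section~\ref{ssec:model}.

\begin{theorem}\label{thm:main}
Let $q=2$ and $q_b\in[1,2]$, and define $\alpha\in[\frac14,\frac12]$ by $q_b=1+\cot\pi\alpha$. Suppose that $(\Omega_\delta,a_\delta,b_\delta,c_\delta)$ converges to $(\Omega,a,b,c)$ in the Carath\'eodory sense, where $c\notin\{a,b\}$. Then the interface converges in law to SLE$(16/3,\rho)$ in $\Omega$ from $a$ to $c$, with force point $b$ and
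\[
\rho=\frac{2-8\alpha}{3}.
\]
\end{theorem}

The case $a=b$ is allowed, and then the force point is immediately to the right of $a$. The values $q_b=2$ and $q_b=1$ give $\rho=0$ and $\rho=-2/3$, which are the cases of \cite{CDHKS} and \cite{KS15,KS16}.

The observable behind Theorem~\ref{thm:main} is a crossing probability. Like Cardy's formula in Carleson's form, its limit is linear in a suitable triangle.

\begin{theorem}\label{thm:cardy}
In the setting of Theorem~\ref{thm:main}, let $a\ne b$ and let $s_\delta$ converge to $s\in(bc)$. Map $(\Omega,a,b,c)$ conformally onto a triangle $a'b'c'$ with angle $\pi/4$ at $a'$ and with $|a'c'|/|a'b'|=q_b/\sqrt2$. Let $s'$ be the image of $s$. Then
\[
\lim_{\delta\to0}\PP\big[(c_\delta a_\delta)\text{ is connected to }(b_\delta s_\delta)\big]=\frac{|b's'|}{|b'c'|}.
\]
\end{theorem}

The calculations are clearer for general $q$, so we use the parameters
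\begin{equation}\label{eq:param}
\sqrt q=2\cos\pi\beta,\qquad \kappa=\frac4{1-\beta},\qquad
\frac{q_b}{\sqrt q}=\frac{\sin\pi(\alpha+\beta)}{\sin\pi\alpha},\qquad
\rho=\frac\kappa2(\beta-\alpha).
\end{equation}
For $q=2$ we have $\beta=1/4$. As $q_b$ decreases from $q$ to $1$, the number $\alpha$ increases from $\beta$ to $1-2\beta$. The force point has conformal weight $\kappa(\alpha^2-\beta^2)/16$. For $q=2$ this equals $(r^2-1)/48$ with $r=4\alpha$, which is the weight $h_{r,r}$ predicted in \cite{JS}.

\begin{remark}
The value $q=2$ is used only through the results (B) and (C) quoted below. Both theorems therefore hold, with the parameters \eqref{eq:param}, for every $q\in(1,4)$ for which (B) and (C) hold. The triangle then has angle $\pi\beta$ and side ratio $q_b/\sqrt q$. The prediction of \cite{JS} also covers $q_b\notin[1,q]$. There the monotonicity that we use fails, and we prove nothing.
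\end{remark}

\subsection{The random cluster model with a boundary weight}\label{ssec:model}

A \emph{tile} is a square whose diagonals are an edge of $\delta\mathbb Z^2$ and its dual edge. A \emph{discrete domain} is a Jordan domain made of tiles. Primal and dual vertices alternate along its boundary. In a configuration $\omega$, each tile carries either an open primal edge or a dual-open dual edge. The critical FK measure gives $\omega$ the weight $\sqrt q^{\,|\omega|}q^{k(\omega)}$, where $|\omega|$ is the number of open edges and $k(\omega)$ is the number of clusters. The primal vertices of a wired arc belong to one cluster.

Choose $a,b,c$ so that $(ca)$ begins and ends with a primal vertex and $(ab)$ with a dual vertex. Put
\[
\Gamma=(bc),\qquad \lambda=q_b/q\in[1/q,1].
\]
Our model is the FK measure with $(ca)$ wired and $(ac)$ free, weighted by $\lambda^{N}$. Here $N$ is the number of clusters that meet $(ca)\cup\Gamma$. Equivalently, the loops that touch $\Gamma$ have weight $q_b/\sqrt q$ and the other loops have weight $\sqrt q$.

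The model has the usual \emph{Markov property}. Given an initial part of the interface, the remaining domain carries a model of the same kind. The point $a$ is replaced by the tip, and $b$ by the last point of $\Gamma$ that the interface has touched, if there is one.

The family is also \emph{self-dual}. Let $N^*$ be the number of dual clusters that meet $(ab)\cup\Gamma$ when only $(ab)$ is dual-wired. The primal and dual clusters induce complementary non-crossing partitions of the boundary, so $N+N^*$ is constant. Dual-wiring all of $(ac)$ multiplies the weight by $q^{1-N^*}$. Hence the dual configuration follows the mirror image of our model, with $(ab)$ wired and with $\lambda^*=1/(q\lambda)$. In other words,
\begin{equation}\label{eq:dual}
q_b^*=q/q_b,\qquad \alpha^*=1-\alpha-\beta .
\end{equation}

All our sequences of domains are uniformly bounded. They \emph{converge in the Carath\'eodory sense} if there are conformal maps $\phi_\delta:\Omega_\delta\to\disc$ and $\phi:\Omega\to\disc$ such that $\phi_\delta^{-1}\to\phi^{-1}$ locally uniformly and the images of the marked points converge. Curves converge if their images in $\overline\disc$ converge uniformly up to reparametrization.

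\subsection{SLE and the known results on the FK Ising model}

A curve in $\half$ with driving function $U_t$ has Loewner maps $g_t$ satisfying $\partial_tg_t=2/(g_t-U_t)$. It is an SLE$(\kappa,\rho)$ from $a$ to $\infty$ with force point $b\ge a$ if $V_t\ge U_t$ and
\begin{equation}\label{eq:sle}
U_t=a+\sqrt\kappa B_t+\int_0^t\frac{\rho\,\de r}{U_r-V_r},\qquad
V_t=b+\int_0^t\frac{2\,\de r}{V_r-U_r},
\end{equation}
where $B$ is a Brownian motion. With the parameters \eqref{eq:param}, the process $(V-U)/\sqrt\kappa$ is a Bessel process of dimension $2-\alpha$.

A \emph{quad} is a topological rectangle. We use three results on the model without boundary weight.

\begin{itemize}
\item[(A)] (\cite{CDH}; \cite[Theorem~1.2]{DMT} for $1\le q<4$.) Suppose that the extremal distance between two opposite sides of a discrete quad is at most $M$. Then, under any boundary conditions, these sides are joined by an open path with probability at least $c(M)>0$. The same holds for dual-open paths.
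\item[(B)] (\cite[Theorem~2]{CDHKS}.) The interface between a wired and a free arc converges to chordal SLE$(\kappa)$, together with its driving function.
\item[(C)] Let $\Omega_\delta$ have free boundary apart from at most one wired arc, and let it converge in the Carath\'eodory sense. Take finitely many quads in $\Omega_\delta$ whose images converge uniformly to piecewise smooth quads in $\overline\disc$. Then the joint law of their crossing events converges. The limit depends only on the limiting quads and arc in $\overline\disc$.
\end{itemize}

Statement (C) is the convergence of the loop ensemble \cite[Theorem~1.1]{KS16}, expressed through crossing events. These events are determined by the loops. By (A) they are stable under small perturbations of the quads, as in \cite{SS}. If there is a wired arc, one first applies (B) and then applies \cite{KS16} in the components left by the interface. Since (C) holds for every approximating sequence, the limits are continuous in the domain and in the quads.

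\subsection{On the structure of the proof}

Kemppainen and Smirnov identify a branch of the exploration tree from two martingales. These come from two versions of the model which differ in the weight given to the loop under exploration. We use this idea twice: to find the value of $\rho$, and to identify the interface. We have no holomorphic observable for $1<q_b<2$, and monotonicity takes its place.

In Section~\ref{sec:cutoff} we give the weight $q_b$ only to finitely many macroscopic clusters. Such a cut-off model has a conformally invariant limit by (C), and the true model dominates it. Section~\ref{sec:limit} shows that a fine cut-off asymptotically dominates any fixed one. The cut-off can therefore be removed, and the result is still conformally invariant.

In Section~\ref{sec:exponent} we run a branch of the exploration tree in this limit and obtain two solutions of a hypergeometric equation. Monotonicity fixes the sign of one coefficient at each end of the interval, which bounds the exponent from one side. This step is inspired by the derivation of the bulk loop weight from $\kappa$ by Miller and Werner \cite{MW}.

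Duality gives the bound from the other side, and Theorem~\ref{thm:cardy} follows in Section~\ref{sec:cardy}. The link between SLE hitting distributions and triangles is due to Dub\'edat \cite{Dub}. Section~\ref{sec:law} solves the martingale problem for the interface, following \cite{KS15,KS16}.

\section{The cut-off models}\label{sec:cutoff}

\subsection{Marks and monotonicity}

Add an auxiliary edge between any two consecutive primal boundary vertices. These edges are open on wired arcs and closed on free arcs. Let $M$ be a set of vertices, called \emph{marks}. A cluster is \emph{marked} if it meets $M$. Put
\[
w(\omega,M)=\sqrt q^{\,|\omega|}\,q^{k(\omega)}\,\lambda^{\#\{\text{marked clusters}\}} .
\]
Opening an edge multiplies $w$ by $\sqrt q$ times
\begin{equation}\label{eq:odds}
\begin{cases}
1&\text{if its endpoints are already connected,}\\
1/(q\lambda)&\text{if they lie in two different marked clusters,}\\
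1/q&\text{otherwise.}
\end{cases}
\end{equation}
Adding a mark multiplies $w$ by $1$ if the cluster is already marked, and by $\lambda$ otherwise. Since $1/q\le\lambda\le1$, all these factors increase with $(\omega,M)$. Thus $w$ satisfies the FKG lattice condition. For boundary cluster weights this observation appears in \cite{GP}.

A \emph{condition} $\xi$ specifies $M$ and declares each edge closed, unrestricted or open. We order conditions by inclusion of the marks and by this order on the edges. Let $Z(\xi)$ be the total weight of the allowed configurations and $\PP^\xi$ the corresponding probability measure. Our model is the case where $(ca)$ is wired and $M=(ca)\cup\Gamma$.

Each $\PP^\xi$ is positively associated, and $\PP^\xi$ increases stochastically with $\xi$; see \cite[Chapter~2]{Gri}. The four functions inequality \cite{AD} gives
\begin{equation}\label{eq:AD}
Z(\xi\vee\xi')\,Z(\xi\wedge\xi')\ge Z(\xi)\,Z(\xi').
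\end{equation}
In a quad with no marks or restrictions in its interior, the conditional law of $\PP^\xi$ given the outside lies between the free and the wired measure. Hence (A) applies to it.

\begin{lemma}\label{lem:compare}
Let $Q$ be a quad with two opposite sides on the free boundary, so that it separates the rest of the domain into two parts. Let $\xi_0\le\xi_1$ be conditions on the first part and $\zeta_0\le\zeta_1$ conditions on the second. Write $Z_{ij}=Z(\xi_i,\zeta_j)$ and define $\PP_{ij}$ likewise. Let $O$ and $O^*$ be the events that the two boundary sides of $Q$ are joined in $Q$ by an open and by a dual-open path. Then
\[
1\le\frac{Z_{11}Z_{00}}{Z_{10}Z_{01}}\le\frac1\lambda\cdot\frac{\PP_{10}[O]}{\PP_{00}[O]}\cdot\frac{\PP_{00}[O^*]}{\PP_{10}[O^*]} .
\]
If there are no marks, the factor $1/\lambda$ can be omitted.
\end{lemma}

\begin{proof}
By \eqref{eq:AD}, the function $\chi(\zeta)=Z(\xi_1,\zeta)/Z(\xi_0,\zeta)$ is increasing. This gives the lower bound.

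On $O$, let $\sigma$ be the open path closest to the second part, and let $\zeta$ fix the configuration on and beyond $\sigma$. The value $\chi(\zeta)$ depends only on $\sigma$ and on whether $\zeta$ connects $\sigma$ to a mark. If it does, we may open and mark everything beyond $\sigma$ without changing $\chi$, so $\chi(\zeta)\ge\chi(\zeta_1)$. Marking $\sigma$ changes each partition function by a factor in $[\lambda,1]$. Hence $\chi(\zeta)\ge\lambda\chi(\zeta_1)$ in all cases, and the factor $\lambda$ is not needed if there are no marks. Summing over $\zeta$ gives
\[
Z_{10}\PP_{10}[O]\ge\lambda\,\chi(\zeta_1)\,Z_{00}\PP_{00}[O].
\]
The same decomposition along a dual path gives $Z_{10}\PP_{10}[O^*]\le\chi(\zeta_0)Z_{00}\PP_{00}[O^*]$. Divide the two inequalities.
\end{proof}

\subsection{Probes}

\begin{definition}
A \emph{probe} is a quad bounded by two disjoint nested crosscuts and two boundary arcs, shaped like a half-annulus standing on the interior of $\Gamma$. In the uniformizing coordinate the crosscuts are smooth and transversal to the boundary. An \emph{arch} is an open path in the probe that joins its two boundary arcs, and a \emph{spoke} is one that joins its two crosscuts. If both exist, all arches and spokes lie in one cluster, and we say that the probe \emph{selects} this cluster.
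\end{definition}

A \emph{family} $\G$ is a finite set of probes whose outer crosscuts cut off disjoint regions. For a condition $\xi$, put
\[
T_\G=\lambda^{\#\{\text{clusters selected by $\G$ and not marked by $\xi$}\}},\qquad
\ZZ_\G(\xi)=\E^\xi[T_\G].
\]
The \emph{cut-off model} is $\PP^\xi_\G=T_\G\,\PP^\xi/\ZZ_\G(\xi)$. It need not be positively associated.

Once the edges of a probe are known, we can replace the probe by a mark on the selected cluster, if there is one. Therefore, given the edges of all probes, the cut-off model is of the form $\PP^{\xi'}$. Given the edges of all probes but one, it is such a measure weighted by a factor in $[\lambda,1]$.

\begin{lemma}\label{lem:holley}
Let $\xi\le\xi'$. Suppose that whenever $\omega\le\omega'$ are allowed by $\xi$ and $\xi'$, every cluster of $\omega$ selected by $\G$ lies in a cluster of $\omega'$ marked by $\xi'$. Then $\PP^{\xi'}$ stochastically dominates $\PP^\xi_\G$.
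\end{lemma}

\begin{proof}
By Holley's criterion it is enough to compare the odds for opening an edge in $\omega$ and in $\omega'$. If the endpoints are connected in $\omega$, the odds are equal. Otherwise, opening the edge lowers the number of selected or marked clusters of $\omega$ by at most one. If it does not lower it, the odds in $\omega$ are at most $\sqrt q/q$, the smallest value allowed by \eqref{eq:odds}. If it does, they equal $\sqrt q/(q\lambda)$. In that case both endpoints lie in selected or marked clusters of $\omega$, hence in marked clusters of $\omega'$. So the odds in $\omega'$ are at least as large.
\end{proof}

\begin{lemma}\label{lem:conv}
In the setting of \textup{(C)}, let $\Gamma$ be an arc of the free boundary, and let the wired arc be marked or unmarked. For a fixed family $\G$, the number $\ZZ_\G$ and the $\PP_\G$-probabilities of crossing events have conformally invariant limits.
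\end{lemma}

\begin{proof}
An open path leaving the inner crosscut of a probe and reaching its outside meets every arch. Hence two selected clusters coincide exactly when the two inner crosscuts are connected, either directly or through the wired arc. So $T_\G$ is a function of finitely many crossing events, and $\lambda^{|\G|}\le T_\G\le1$. Apply (C).
\end{proof}

\section{Removing the cut-off}\label{sec:limit}

By Lemma~\ref{lem:conv} we may study the limits of the cut-off models in any convenient domain. Call a bounded simply connected domain $D$ \emph{flat} if $\Gamma$ is a real segment and $D$ coincides with $\half$ near its closure. We rescale so that $\Gamma=[0,1]$. The \emph{standard family} $\G_n$ consists of the half-annuli with radii $1/(10n)$ and $1/(5n)$ around the points $(j-\frac12)/n$, $1\le j\le n$.

A \emph{state} $X$ consists of a hull $K$, meaning that $D\setminus K$ is a simply connected domain, and a boundary arc $A$ of $D\setminus K$. Both are at positive distance from $\Gamma$, and both may be empty. The arc is marked or unmarked. We discretize $X$ by closing the edges in $K$, wiring $A$, and leaving the rest of the boundary free. We keep the notation $\ZZ_\G(X)$ for the limit as $\delta\to0$.

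Write $X\le X'$ if the discretizations are ordered conditions. Any two states have a common lower bound, obtained by uniting the hulls and removing the wiring. A family is \emph{admissible} for two states if it lies in a closed neighborhood $\mathcal V$ of $\Gamma$ which is separated from their hulls and arcs by a quad $Q$ as in Lemma~\ref{lem:compare}.

\begin{proposition}\label{prop:limit}
For any two states, the limit
\[
R(X',X)=\lim_{n\to\infty}\frac{\ZZ_{\G_n}(X')}{\ZZ_{\G_n}(X)}
\]
exists. The ratios are bounded above and below by positive constants that depend only on the separating quad $Q$. If $X\le X'$, then for every admissible family $\G$,
\begin{equation}\label{eq:sup}
R(X',X)\ge \ZZ_\G(X')/\ZZ_\G(X).
\end{equation}
\end{proposition}

\subsection{An a priori bound}

We first show that a fine family marks every macroscopic path that comes close to $\Gamma$. Write $S_\eta=[0,1]\times[0,\eta]$, so that $\G_n$ lies in $S_{1/n}$.

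\begin{lemma}\label{lem:hook}
Let $J'\subset(\eta,1-\eta)$ be an interval, and let $\sigma$ be a bottom-to-top crossing of the rectangle $J'\times[1/n,\eta]$. Condition $\PP^X_{\G_n}$ on $\sigma$ being open and on any states of edges of the rectangle to the left of $\sigma$. For small $\delta$, the probability that $\sigma$ is not connected in $S_\eta$ to a mark of $\G_n$ is at most $C(n\eta)^{-c}$.
\end{lemma}

\begin{proof}
Let $x$ be the lower endpoint of $\sigma$. There are of order $\log(n\eta)$ disjoint annuli $\{r<|z-x|<4r\}$ with $100/n\le r\le\eta/8$. It suffices to show that the connection occurs within one such annulus with probability at least $c$, conditionally on everything outside it.

Condition for a moment also on $S_{1/n}$. By (A), with probability at least $c$ there is an open path in $\{2r<|z-x|<3r\}$ from $\sigma$ to the top of $S_{1/n}$ on the right of $x$. The bound remains true after averaging over $S_{1/n}$.

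Explore the innermost such path $\sigma'$ from the inside, and call its endpoint $x'$. This reveals nothing in $S_{1/n}$ and nothing on the outer side of $\sigma'$. Take the probe whose center is between $2/n$ and $3/n$ to the right of $x'$, and condition on all the other probes.

Consider the curves that rise from the inner crosscut of this probe to height $1/n$, and then turn counterclockwise around $x'$ until they meet $\sigma\cup\sigma'$. They avoid all revealed edges, and their extremal length is bounded. The conditional measure is a measure $\PP^{\xi'}$ weighted by a factor in $[\lambda,1]$. By (A) and positive association, with probability at least $c\lambda$ the probe has an arch and its inner crosscut is connected to $\sigma\cup\sigma'$. The probe then marks the cluster of $\sigma$.
\end{proof}

\subsection{Convergence of the ratios}

\begin{proof}[Proof of Proposition~\ref{prop:limit}]
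By passing through a common lower bound we may assume $X\le X'$. For a configuration with marks $\xi$ on $\mathcal V$, put
\[
\psi(\xi)=Z(\xi,X')/Z(\xi,X),
\]
and normalize this function so that $\min\psi=1$. It is increasing by \eqref{eq:AD}. By Lemma~\ref{lem:compare} and (A) it is bounded by a constant that depends only on $Q$. Summing over the configuration on $\mathcal V$, with the marks produced by $\G$, we get
\begin{equation}\label{eq:psi}
\frac{\ZZ_\G(X')}{\ZZ_\G(X)}=\frac{\E^X_\G[\psi]}{\E^X[\psi]} .
\end{equation}
This proves the bounds on the ratios. We will show that for fixed admissible $\G$,
\begin{equation}\label{eq:goal}
\E^X_{\G_n}[\psi]\ge\E^X_\G[\psi]-o(1).
\end{equation}
Here $o(1)$ refers to $\delta\to0$, then $n\to\infty$, and then $\eta\to0$ for an auxiliary parameter $\eta$. Taking $\G=\G_m$ and letting $m\to\infty$ then shows that the limit exists, and \eqref{eq:sup} follows.

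Let $\xi_n$ be the condition $X$ with all edges of $S_{1/n}$ closed, and write $\E_n$ for $\E^{\xi_n}$. Truncate the probes of $\G$ by removing $S_{1/n}$, and let $T$ be the corresponding weight. Under $\E_n$, the function $\psi$ next to a factor $T$ is evaluated with the marks of these truncated probes. They stand on $J\times\{1/n\}$ for a fixed compact interval $J\subset(0,1)$. Fix a slightly larger interval $J'$, and take $\eta$ so small that every arch must leave $S=S_\eta$.

\emph{Step 1: a coupling.} Sample $\omega$ from $\PP^{\xi_n}$ and $\omega'$ from $\PP^X_{\G_n}$ edge by edge outside $S_{1/n}$, using the same uniform variable for both. Given $S_{1/n}$, the second measure is $\PP^{\xi'}$ for some $\xi'\ge\xi_n$. Hence $\omega\le\omega'$, whatever adaptive order we use.

We choose the order so as to discover, from left to right, the clusters of $\omega$ in $J'\times[1/n,\eta]$ that cross this rectangle vertically. We first find the leftmost crossing, then the rest of its cluster, then the next crossing, and so on. Lemma~\ref{lem:hook} applies to $\omega'$ each time a crossing is found. By (A), the number of these clusters is tight for fixed $\eta$. Also by (A), with probability $1-o(1)$ no cluster of $\omega|_S$ joins $J\times\{1/n\}$ to a vertical side of the rectangle.

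The following event $\mathcal E$ therefore has probability $1-o(1)$: every cluster of $\omega|_S$ that joins $J\times\{1/n\}$ to $D\setminus S$ lies in a marked cluster of $\omega'|_S$.

\emph{Step 2: comparison outside $S$.} On $\mathcal E$, the hypothesis of Lemma~\ref{lem:holley} holds for the conditions given by $\omega|_S$ and $\omega'|_S$, because every arch starts on $J\times\{1/n\}$ and leaves $S$. In the resulting coupling, each mark of the lower configuration is connected in $\mathcal V$ to a mark of the upper one. Since $\psi$ is increasing and bounded,
\begin{equation}\label{eq:step2}
\E^X_{\G_n}[\psi]\ge\E_n\left[\frac{\E_n[\psi T\mid\omega|_S]}{\E_n[T\mid\omega|_S]}\right]-o(1).
\end{equation}

\emph{Step 3: the denominator is almost constant.} Let $\omega^-$ have the law of $X$ with all of $S$ closed. We can couple it so that $\omega^-\le\omega$ and $\omega^-$ is independent of $\omega|_S$. Let $T^-$ be its weight, computed with the probes truncated by $S$.

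Let $F$ be one of the crossing events that determine $T$, and let $F^-$ be its version for $T^-$. For an arch, both $\{\omega\in F\}$ and $\{\omega^-\in F^-\}$ are contained in $\{\omega\in F^-\}$. For the other events, $\{\omega^-\in F^-\}$ is contained in $\{\omega\in F\}$. In each case, by (C), the probabilities of the events involved have the same limit. Hence $T=T^-$ with probability $1-o(1)$. By independence,
\[
\E_n\big|\E_n[T\mid\omega|_S]-\E_n[T]\big|=o(1).
\]
As $T\ge\lambda^{|\G|}$, the right-hand side of \eqref{eq:step2} equals $\E_n[\psi T]/\E_n[T]-o(1)$.

\emph{Step 4: return to $D$.} By \eqref{eq:psi} in the domain $D\setminus S_{1/n}$, the ratio $\E_n[\psi T]/\E_n[T]$ is the product of $\E_n[\psi]$, taken without marks, and of $\ZZ_\G(X')/\ZZ_\G(X)$ computed in that domain. By (C), the second factor tends to its value in $D$.

The quantity $\E^X[\psi]/\E_n[\psi]$ is the ratio in Lemma~\ref{lem:compare}, for $S_{1/n}$ closed or unrestricted on one side of $Q$, and $X$ or $X'$ on the other. A mark on the wired arc can be erased here, since it is the only mark and contributes a constant factor. By (C), the upper bound in the lemma tends to $1$. This proves \eqref{eq:goal}.
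\end{proof}

\begin{corollary}\label{cor:R}
The ratio $R$ is invariant under conformal maps between flat domains that preserve $\Gamma$. If $X\le X'$, then $R(X',X)\ge1$, and $R(X',X)$ does not decrease when $\Gamma$ is enlarged.
\end{corollary}

\begin{proof}
Let $X\le X'$. For large $m$, the conformal image of $\G_m$ is admissible in the other domain. By Lemma~\ref{lem:conv} and \eqref{eq:sup}, each of the two values of $R$ is at least the other. For the remaining claims, apply \eqref{eq:sup} to the empty family and to the standard families of the smaller arc.
\end{proof}

\subsection{Dependence on the hull}

From now on we use the coordinate in which the domain is $\half$ and $\Gamma=[b,\infty]$. Let $f(K)=R(\half\setminus K,\half)$, where neither state has a wired arc.

\begin{lemma}\label{lem:h}
There is $h\ge0$ such that $f(K_t)=g_t'(b)^h$ for every Loewner hull $K_t$ with a continuous driving function that stays away from $\Gamma$.
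\end{lemma}

\begin{proof}
We follow the argument for restriction exponents in \cite[Section~3]{LSW}.

First, $f$ is continuous under Carath\'eodory convergence of hulls that stay uniformly away from $\Gamma$. By taking unions, it is enough to compare nested hulls with the same limit. By \eqref{eq:psi}, the ratio of the two values of $f$ is at most $\max\psi/\min\psi$. This is the ratio in Lemma~\ref{lem:compare}, with the two hulls as $\xi_0,\xi_1$ and with $\mathcal V$ entirely closed or entirely open as $\zeta_0,\zeta_1$. The marks can be erased, since they lie in a single cluster. By (C), the ratio tends to $1$.

By Corollary~\ref{cor:R}, the function $f$ is at most $1$, is invariant under dilations about $b$, and is multiplicative under composition of hulls. The Loewner hulls with $g_t(b)-U_t\equiv1$ form a semigroup with $g_t'(b)=e^{-2t}$. On them $f=e^{-2ht}$ for some $h\ge0$. Dilation and composition give the formula whenever $g_t(b)-U_t$ is piecewise constant. The general case follows by continuity.
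\end{proof}

\section{Determination of the exponent}\label{sec:exponent}

Define $\bar\alpha\ge\beta$ by $h=\kappa(\bar\alpha^2-\beta^2)/16$. The aim of this section is the following bound.

\begin{proposition}\label{prop:alpha}
We have $\bar\alpha\ge\alpha$.
\end{proposition}

\subsection{Two martingales of a branch}

Let $d<a<b$, and let $X_{\mathrm u}$ and $X_{\mathrm m}$ be the states in $\half$ in which $(d,a)$ is wired and is unmarked or marked, respectively. By conformal invariance,
\[
R(X_{\mathrm u},\half)=\zu(x),\qquad R(X_{\mathrm m},\half)=\zm(x),\qquad x=\frac{b-a}{b-d}\in(0,1).
\]
By Corollary~\ref{cor:R}, both functions are at least $1$ and are non-increasing in $x$.

Consider chordal SLE$(\kappa)$ from $a$ to $d$. Until it separates $d$ from $\infty$, it is an SLE$(\kappa,\kappa-6)$ towards $\infty$ with force point $d$ \cite{SW}, that is, a branch of the exploration tree. Put $x_t=(g_t(b)-U_t)/(g_t(b)-g_t(d))$.

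\begin{lemma}\label{lem:ode}
For $z=\zu$ and $z=\zm$, the process $g_t'(b)^hz(x_t)$ is a local martingale until $x_t$ reaches $0$ or $1$. Both functions solve
\begin{equation}\label{eq:ode}
z''+\Big(\frac{1-\beta}x-\frac{2\beta}{1-x}\Big)z'-\frac{\bar\alpha^2-\beta^2}{4x^2}\,z=0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $X_t$ be the state left by the curve at time $t$. Stop when $x_t$ leaves a compact interval or when the curve enters a fixed neighborhood of $\Gamma$. On the lattice, for large $n$, the Markov property shows that $\ZZ_{\G_n}(X_t)$ is the conditional expectation of $T_{\G_n}$. By (B) and Lemma~\ref{lem:conv}, it is a martingale for the SLE in the limit $\delta\to0$.

Divide by $\ZZ_{\G_n}(\half)$ and let $n\to\infty$. By Proposition~\ref{prop:limit} the ratio converges boundedly to
\[
R(X_t,\half\setminus K_t)\,f(K_t)=z(x_t)\,g_t'(b)^h .
\]
Now shrink the neighborhood of $\Gamma$. Optional stopping and the Feynman--Kac formula show that $z$ coincides, on each compact interval, with a smooth solution of
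\[
\Big[\frac\kappa2\partial_a^2+\frac{\kappa-6}{a-d}\partial_a+\frac2{b-a}\partial_b+\frac2{d-a}\partial_d-\frac{2h}{(b-a)^2}\Big]z(x)=0 .
\]
This reads $\frac\kappa2z''+(\frac2x-\frac{\kappa-4}{1-x})z'-\frac{2h}{x^2}z=0$, which is \eqref{eq:ode}.
\end{proof}

\subsection{Behavior at the endpoints}

\begin{lemma}\label{lem:ends}
\begin{enumerate}
\item $\zm(x)/\zu(x)\to1$ as $x\to1$.
\item $\zm(x)/\zu(x)\to1/\lambda$ as $x\to0$.
\item For $0<L<L'$, the ratio $\zm\big(\frac \ell{\ell+L'}\big)\big/\zm\big(\frac \ell{\ell+L}\big)$ is non-increasing in $\ell>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F$ be the event that the cluster of the wired arc is selected. By the definition of $T_\G$,
\[
\ZZ_\G(X_{\mathrm m})/\ZZ_\G(X_{\mathrm u})=1+(\lambda^{-1}-1)\,\PP_\G^{X_{\mathrm u}}[F].
\]

(1) Shrink the wired arc to a point. The event $F$ requires an open path from this arc to a fixed neighborhood of $\Gamma$. By (A), its probability tends to $0$, uniformly over the families in that neighborhood.

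(2) Choose a flat domain whose boundary is straight along the wired arc too, and let $b-a\to0$. Fix $k$. Take $k$ disjoint half-annuli of a fixed modulus around $b$, and place a probe of comparable size in each. When $b-a$ is small, each half-annulus joins the wired arc to $\Gamma$. Given the configuration outside one of them, its probe selects the cluster of the wired arc with probability at least $c\lambda$, by (A) and positive association. For this family, $\PP_\G^{X_{\mathrm u}}[F]\ge1-(1-c\lambda)^k$. Now use \eqref{eq:sup} and the bound $\zm/\zu\le1/\lambda$.

(3) This ratio is $R(X',X)$ for the marked wired arcs $(a-L',a)$ and $(a-L,a)$, with $\Gamma=[a+\ell,\infty]$. Apply Corollary~\ref{cor:R}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:alpha}]
Suppose that $\bar\alpha<\alpha$. Then $\beta\le\bar\alpha<1-2\beta$, and \eqref{eq:ode} has the basis of solutions
\[
P_\pm(x)=x^{(\beta\mp\bar\alpha)/2}\,{}_2F_1(\beta\mp\bar\alpha,\beta;1\mp\bar\alpha;x).
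\]
By Gauss's connection formula, $P_\pm(x)=v_\pm+s_\pm(1-x)^{1-2\beta}+O(1-x)$ as $x\to1$, where
\[
v_\pm=\frac{\Gamma(1\mp\bar\alpha)\Gamma(1-2\beta)}{\Gamma(1-\beta)\Gamma(1-\beta\mp\bar\alpha)},\qquad
s_\pm=\frac{\Gamma(1\mp\bar\alpha)\Gamma(2\beta-1)}{\Gamma(\beta)\Gamma(\beta\mp\bar\alpha)} .
\]
Here $\Gamma(\cdot)$ is Euler's function. Note that $v_\pm>0$ and $s_-<0$.

Since $\zu\ge1$ and $P_-(0+)=0$, the coefficient of $P_+$ in $\zu$ is positive. By Lemma~\ref{lem:ends}(2) we can write
\[
\zu=C(P_++k_{\mathrm u}P_-),\qquad \zm=\lambda^{-1}C(P_++k_{\mathrm m}P_-),\qquad C>0 .
\]

The function $\zu$ is non-increasing, so its coefficient of $(1-x)^{1-2\beta}$ is non-negative. This means that $k_{\mathrm u}\le-s_+/s_-$.

As $\ell\to0$, the ratio in Lemma~\ref{lem:ends}(3) equals
\[
(L'/L)^{(\bar\alpha-\beta)/2}\Big(1+k_{\mathrm m}\big(L'^{-\bar\alpha}-L^{-\bar\alpha}\big)\ell^{\bar\alpha}+o(\ell^{\bar\alpha})\Big),
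\]
because $\bar\alpha<1$. It is non-increasing in $\ell$, so $k_{\mathrm m}\ge0$.

Finally, Lemma~\ref{lem:ends}(1) and the reflection formula give
\[
\frac1\lambda=\frac{v_++k_{\mathrm u}v_-}{v_++k_{\mathrm m}v_-}
\le1-\frac{s_+v_-}{s_-v_+}
=1+\frac{\sin\pi(\bar\alpha-\beta)}{\sin\pi(\bar\alpha+\beta)}
=\frac{\sqrt q\,\sin\pi\bar\alpha}{\sin\pi(\bar\alpha+\beta)} .
\]
The right-hand side is strictly increasing in $\bar\alpha$, and by \eqref{eq:param} it equals $1/\lambda$ at $\alpha$. This contradicts $\bar\alpha<\alpha$.
\end{proof}

\section{The scaling limit of the observable}\label{sec:cardy}

Use the coordinate in $\half$ in which $a<b<s<c=\infty$, and put
\begin{equation}\label{eq:H}
u=\frac{b-a}{s-a},\qquad
H_\alpha(u)=\frac{\int_u^1v^{\alpha-1}(1-v)^{-\alpha-\beta}\,\de v}{\int_0^1v^{\alpha-1}(1-v)^{-\alpha-\beta}\,\de v}.
\end{equation}
The integral is the Schwarz--Christoffel map onto a triangle with angles $\pi\beta$, $\pi(1-\alpha-\beta)$ and $\pi\alpha$ at $a'$, $b'$ and $c'$. By the law of sines and \eqref{eq:param}, $|a'c'|/|a'b'|=q_b/\sqrt q$. Thus Theorem~\ref{thm:cardy} says that the crossing probability, which we denote by $p_\delta(s)$, tends to $H_\alpha(u)$.

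\begin{proof}[Proof of Theorem~\ref{thm:cardy}]
It suffices to prove that, for every $q_b\in[1,q]$,
\begin{equation}\label{eq:lower}
\liminf_{\delta\to0}p_\delta(s)\ge H_\alpha(u).
\end{equation}
Indeed, $1-p_\delta(s)$ is the probability of a dual connection from $(ab)$ to $(sc)$. By \eqref{eq:dual} and \eqref{eq:lower} for the dual model, its lower limit is at least $H_{\alpha^*}(1-u)=1-H_\alpha(u)$.

\emph{Step 1: comparison with the cut-off model.} Fix $d<a$ and a small $\eps>0$. Let $F_\eps$ be the event that $(d,a)$ is connected to the $\eps$-neighborhood of $[b,s]$. Transport $\G_n$ from a flat domain to $\Omega_\delta$. By Lemma~\ref{lem:holley}, our model dominates $\PP^{X_{\mathrm m}}_{\G_n}$. Hence
\begin{equation}\label{eq:dom}
\liminf_{\delta\to0}\PP[F_\eps]\ge\lim_{\delta\to0}\PP^{X_{\mathrm m}}_{\G_n}[F_\eps].
\end{equation}
By Lemma~\ref{lem:conv}, we may compute the right-hand side in the flat domain.

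\emph{Step 2: the interface of the cut-off model.} Explore the interface from $a$, stopped as in Lemma~\ref{lem:ode}. Its density with respect to the unweighted interface is $\ZZ_{\G_n}(X_t)/\ZZ_{\G_n}(X_0)$. As $\delta\to0$ and then $n\to\infty$, its law therefore tends to that of SLE$(\kappa)$ weighted by $g_t'(b)^h\zm(x_t)$. By Girsanov's theorem,
\[
\de U_t=\sqrt\kappa\,\de B_t+\frac{\kappa-6}{U_t-g_t(d)}\,\de t+\frac{\kappa\,x_t\,\zm'(x_t)/\zm(x_t)}{U_t-g_t(b)}\,\de t .
\]
Since $\zm\ge1$ solves \eqref{eq:ode}, we have $x\zm'/\zm\to(\beta-\bar\alpha)/2$ as $x\to0$. So as $d\to-\infty$ the drift tends, locally uniformly, to that of SLE$(\kappa,\bar\rho)$ with $\bar\rho=\kappa(\beta-\bar\alpha)/2$.

Let $u_t=(g_t(b)-U_t)/(g_t(s)-U_t)$, and let $\tau$ be its exit time from $(\eta,1-\eta)$. Under SLE$(\kappa,\bar\rho)$, It\^o's formula shows that $u_t$ is a time change of the diffusion with generator
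\[
\partial_u^2+\Big(\frac{1-\bar\alpha}u-\frac{\bar\alpha+\beta}{1-u}\Big)\partial_u .
\]
Its scale density is $v^{\bar\alpha-1}(1-v)^{-\bar\alpha-\beta}$. The ratio of this density to the one in \eqref{eq:H} is $(v/(1-v))^{\bar\alpha-\alpha}$, which is non-decreasing by Proposition~\ref{prop:alpha}. Hence $u_\tau=\eta$ with probability at least $H_\alpha(u)-o(1)$ as $\eta\to0$.

Suppose that $u_\tau=\eta$ and that $|d|$ is large. In the coordinate $g_\tau$ there are of order $\log(1/\eta)$ disjoint dyadic half-annuli around $U_\tau$ which join the wired arc to the image of a compact part of $[b,s)$. For large $n$ they meet no probe outside the $\eps$-neighborhood of $[b,s]$. By (A), the conditional probability of $F_\eps$ is at least $1-C\eta^c$.

Let $\widetilde F_\eps\supset F_\eps$ be the event that $(ca)$ is connected to the $\eps$-neighborhood of $[b,s]$. Letting $n\to\infty$, then $d\to-\infty$, and then $\eta\to0$ in \eqref{eq:dom}, we obtain $\liminf_{\delta\to0}\PP[\widetilde F_\eps]\ge H_\alpha(u)$.

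\emph{Step 3: touching the boundary.} On $\widetilde F_\eps$, the interface of our model reaches the $\eps$-neighborhood of $[b,s]$. Stop it at that moment, near a point $x\in[b,s]$. It has not touched $\Gamma$ beyond $s+\sqrt\eps$, since this would have cut the neighborhood off.

Suppose that it has not touched $\Gamma$ at all. Then each circle around $x$ with radius between $2\eps$ and $\sqrt\eps$ contains an arc from $\Gamma$ to the wired side of the interface. By (A), this side is connected to $(b,s+\sqrt\eps)$ with probability at least $1-C\eps^c$. Therefore
\[
\liminf_{\delta\to0}p_\delta(s+\sqrt\eps)\ge H_\alpha(u)-C\eps^c .
\]
Replace $s$ by $s-\sqrt\eps$ and let $\eps\to0$ to get \eqref{eq:lower}.
\end{proof}

\section{Determining the law of the interface from the observable}\label{sec:law}

\subsection{A priori bounds}

Consider a quad which has two opposite sides on the boundary and does not separate $a$ from $c$. If the interface crosses it, then the quad is crossed lengthwise by an open or by a dual-open path. By (A), this has probability at most $1/2$ when the extremal length is large. By the Markov property, the same bound holds at all stopping times.

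This is the crossing condition of \cite{KS17}; see also \cite[Theorem~3]{CDHKS}. It implies that the conformal images of the interfaces are tight. Every subsequential limit is a Loewner curve, the driving functions converge along the subsequence, and the limit $U_t$ is H\"older continuous with every exponent less than $1/2$.

Fix such a limit. Let $V_t$ be the image under $g_t$ of the larger of $b$ and the rightmost real point of the hull, and put $Y_t=V_t-U_t$. The image of the last point of $\Gamma$ touched by the discrete interface converges to $V_t$. Indeed, a boundary segment that is almost cut off by the curve has small harmonic measure from infinity. By \cite[Appendix~A]{KS16},
\begin{equation}\label{eq:V}
V_t=b+\int_0^t\frac{2\,\de r}{Y_r}+\Lambda_t ,
\end{equation}
where the integral is finite, and $\Lambda$ is non-decreasing and is constant on the intervals where $Y>0$. In particular, the zero set of $Y$ has Lebesgue measure zero.

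\subsection{Simple martingales}

Fix a time $t_0$ and constants $\eta,L>0$. Let $\tau$ be the first time after $t_0$ at which $Y\le\eta$, $|U|\ge L$ or $t\ge L$. For small $\delta$, the discrete interface does not touch $\Gamma$ during $[t_0,\tau)$.

Take $s$ large. The conditional probability that the wired cluster meets the remaining part of $\Gamma$ to the left of $s$ is a bounded martingale. By the Markov property, it is the crossing probability of Theorem~\ref{thm:cardy} in the slit domain. That theorem holds for every approximating sequence, so we can pass to the limit. It follows that
\[
H_\alpha\Big(\frac{Y_t}{g_t(s)-U_t}\Big),\qquad t\in[t_0,\tau],
\]
is a martingale.

We now expand as $s\to\infty$. We have $g_t(s)=s+O(1/s)$ and
\[
1-H_\alpha(u)=Cu^\alpha\Big(1+\frac{\alpha(\alpha+\beta)}{1+\alpha}\,u+O(u^2)\Big).
\]
Thus $C^{-1}s^\alpha(1-H_\alpha)=M_t+\alpha N_t/s+O(s^{-2})$, uniformly on $[t_0,\tau]$, where
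\[
M_t=Y_t^\alpha,\qquad N_t=Y_t^\alpha V_t-\frac{1-\beta}{1+\alpha}\,Y_t^{1+\alpha}.
\]
Consequently $M$ and $N$ are martingales on $[t_0,\tau]$.

\subsection{Solution of the martingale problem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Where $Y>0$, the process $Y=M^{1/\alpha}$ is a semimartingale and $\de V_t=2\,\de t/Y_t$. By It\^o's formula, the finite variation part of $\de N_t$ is
\[
Y_t^{\alpha-1}\Big(2\,\de t-\frac{1-\beta}2\,\de\langle Y\rangle_t\Big).
\]
It vanishes, so $\de\langle Y\rangle_t=\kappa\,\de t$. Since $Y^\alpha$ is a local martingale, the drift of $Y$ is $\kappa(1-\alpha)/(2Y)=(\rho+2)/Y$.

Thus $Y/\sqrt\kappa$ solves the Bessel equation of dimension $2-\alpha$ away from zero, and it spends no time at zero. It is therefore the instantaneously reflecting Bessel process \cite[Section~3.1]{She}. Since $2-\alpha>1$,
\begin{equation}\label{eq:Y}
Y_t=Y_0-\sqrt\kappa B_t+(\rho+2)\int_0^t\frac{\de r}{Y_r}
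\end{equation}
for a Brownian motion $B$.

It remains to show that $\Lambda=0$, for which we use the regularity argument of \cite{KS15}. By \eqref{eq:Y}, the integral $\int_0^t\de r/Y_r$ is H\"older continuous with every exponent less than $1/2$. The same holds for $U$ and $Y$, and hence for $\Lambda$ by \eqref{eq:V}. The function $\Lambda$ increases only on the zero set of $Y$, which has Hausdorff dimension $\alpha/2<1/2$. So the range of $\Lambda$ has Lebesgue measure zero, and $\Lambda=0$.

Equations \eqref{eq:V} and \eqref{eq:Y} now give \eqref{eq:sle}. Every subsequential limit is therefore SLE$(\kappa,\rho)$, and the whole sequence converges. For $q=2$, the relations \eqref{eq:param} read $\kappa=16/3$, $q_b=1+\cot\pi\alpha$ and $\rho=(2-8\alpha)/3$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AD} R.~Ahlswede and D.~E. Daykin. An inequality for the weights of two families of sets, their unions and intersections. \emph{Z. Wahrsch. Verw. Gebiete} 43 (1978).

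\bibitem{ADHLM} E.~Averous, H.~Duminil-Copin, T.~He, P.~Lammers and I.~Manolescu. Conformal invariance of the planar four-state Potts model and its random-cluster representation. arXiv:2610.08507.

\bibitem{Car} J.~Cardy. Boundary conditions, fusion rules and the Verlinde formula. \emph{Nuclear Phys. B} 324 (1989).

\bibitem{CDH} D.~Chelkak, H.~Duminil-Copin and C.~Hongler. Crossing probabilities in topological rectangles for the critical planar FK-Ising model. \emph{Electron. J. Probab.} 21 (2016).

\bibitem{CDHKS} D.~Chelkak, H.~Duminil-Copin, C.~Hongler, A.~Kemppainen and S.~Smirnov. Convergence of Ising interfaces to Schramm's SLE curves. \emph{C. R. Math. Acad. Sci. Paris} 352 (2014).

\bibitem{DJS} J.~Dubail, J.~L. Jacobsen and H.~Saleur. Conformal two-boundary loop model on the annulus. \emph{Nuclear Phys. B} 813 (2009).

\bibitem{Dub} J.~Dub\'edat. SLE and triangles. \emph{Electron. Commun. Probab.} 8 (2003).

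\bibitem{DMT} H.~Duminil-Copin, I.~Manolescu and V.~Tassion. Planar random-cluster model: fractal properties of the critical phase. \emph{Probab. Theory Related Fields} 181 (2021).

\bibitem{GP} A.~Glazman and R.~Peled. On the transition between the disordered and antiferroelectric phases of the 6-vertex model. \emph{Electron. J. Probab.} 28 (2023).

\bibitem{Gri} G.~Grimmett. \emph{The Random-Cluster Model}. Springer, 2006.

\bibitem{JS} J.~L. Jacobsen and H.~Saleur. Conformal boundary loop models. \emph{Nuclear Phys. B} 788 (2008).

\bibitem{KS17} A.~Kemppainen and S.~Smirnov. Random curves, scaling limits and Loewner evolutions. \emph{Ann. Probab.} 45 (2017).

\bibitem{KS15} A.~Kemppainen and S.~Smirnov. Conformal invariance of boundary touching loops of FK Ising model. \emph{Comm. Math. Phys.} 369 (2019).

\bibitem{KS16} A.~Kemppainen and S.~Smirnov. Conformal invariance in random cluster models. II. Full scaling limit as a branching SLE. arXiv:1609.08527.

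\bibitem{KL} L.~K\"ohler-Schindler and M.~Lehmkuehler. The fuzzy Potts model in the plane: scaling limits and arm exponents. arXiv:2209.12529.

\bibitem{Kos} I.~Kostov. Boundary loop models and 2D quantum gravity. \emph{J. Stat. Mech.} (2007).

\bibitem{LSW} G.~Lawler, O.~Schramm and W.~Werner. Conformal restriction: the chordal case. \emph{J. Amer. Math. Soc.} 16 (2003).

\bibitem{MSW17} J.~Miller, S.~Sheffield and W.~Werner. CLE percolations. \emph{Forum Math. Pi} 5 (2017).

\bibitem{MSW21} J.~Miller, S.~Sheffield and W.~Werner. Non-simple conformal loop ensembles on Liouville quantum gravity and the law of CLE percolation interfaces. \emph{Probab. Theory Related Fields} 181 (2021).

\bibitem{MW} J.~Miller and W.~Werner. Connection probabilities for conformal loop ensembles. \emph{Comm. Math. Phys.} 362 (2018).

\bibitem{OAI} OpenAI. Conformal limits of critical square-lattice random-cluster interfaces. Preprint, github.com/openai/math, 2026.

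\bibitem{SS} O.~Schramm and S.~Smirnov. On the scaling limits of planar percolation. \emph{Ann. Probab.} 39 (2011).

\bibitem{SW} O.~Schramm and D.~B. Wilson. SLE coordinate changes. \emph{New York J. Math.} 11 (2005).

\bibitem{She} S.~Sheffield. Exploration trees and conformal loop ensembles. \emph{Duke Math. J.} 147 (2009).

\bibitem{Smi} S.~Smirnov. Conformal invariance in random cluster models. I. Holomorphic fermions in the Ising model. \emph{Ann. of Math.} 172 (2010).

\end{thebibliography}
\end{document}
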